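# Convergence groups on the 2-sphere: the finitely presented case, and a counterexample to the Martin–Skora conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finitely presented torsion-free convergence group of orientation-preserving homeomorphisms of $S^2$ is hyperbolic relative to free abelian subgroups of rank two. No geometric finiteness is assumed. Combined with the recent solution of Cannon's conjecture, our results show that every such group is isomorphic to a Kleinian group. We also construct an infinitely generated, torsion-free, purely loxodromic convergence group on $S^2$ that is not isomorphic to any discrete group of isometries of $\mathbb H^3$. This disproves the Martin–Skora conjecture in its general form.

## 1. Introduction

A sequence of homeomorphisms $\varphi_n$ of $S^2$ *collapses to $s$*, with *repeller* $r$, if $\varphi_n\to s$ locally uniformly on $S^2-\{r\}$. A group of homeomorphisms is a *convergence group* if every sequence of distinct elements has a collapsing subsequence.

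Convergence groups on the circle are Fuchsian, by work of Tukia, Gabai and Casson–Jungreis. In 1989 Martin and Skora [MS] conjectured that every convergence group on $S^2$ is *covered* by a discrete subgroup of $\operatorname{Isom}\mathbb H^3$. This means that the two groups are isomorphic and that a suitable monotone map of the sphere intertwines their actions.

The strongest previous results concern geometrically finite actions.

- For actions that are cocompact on triples, the problem is Cannon's conjecture. Markovic [Ma] and Haïssinsky [Ha] proved it for cubulated groups. A proof in general appears in a September 2026 preprint of OpenAI [O].
- Groves, Manning and Sisto [GMS] showed that Cannon's conjecture implies its analogue with rank-two cusps.
- Hruska and Walsh [HW] proved the Martin–Skora conjecture for geometrically finite groups that virtually have no 2-torsion, provided that the limit set contains no Sierpiński carpet or the relative Cannon conjecture holds.

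Criteria such as Swenson's bootstrapping theorem [Sw] give only the convergence property, so these results do not apply to them. We show that finite presentability can replace geometric finiteness.

Call a group *toral* if it is torsion-free and hyperbolic relative to a finite, possibly empty, family of subgroups isomorphic to $\mathbb Z^2$.

**Theorem A.** *Let $G$ be a torsion-free convergence group of orientation-preserving homeomorphisms of $S^2$. Suppose that $G$ is finitely presented or, more generally, of type $FP_2$ over $\mathbb Q$. Then $G$ is toral. If $G$ is one-ended and not $\mathbb Z^2$, then it embeds in a toral group with Bowditch boundary $S^2$.*

**Theorem B.** *Cannon's conjecture, as proved in [O], implies that every group in Theorem A is isomorphic to a geometrically finite discrete subgroup of $\mathrm{PSL}_2(\mathbb C)$.*

**Theorem C.** *There is a torsion-free convergence group of orientation-preserving homeomorphisms of $S^2$, all of whose nontrivial elements are loxodromic, that is not isomorphic to any discrete subgroup of $\operatorname{Isom}\mathbb H^3$. In particular, the Martin–Skora conjecture is false.*

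Theorem B and the Main Theorem of [Sw] give the following recognition theorem.

**Corollary D.** *Let $G$ be a finitely presented torsion-free group of orientation-preserving homeomorphisms of $S^2$ that preserves a family $\mathcal A$ of continua. Suppose that:*

- *for each $\epsilon>0$, only finitely many members of $\mathcal A$ have diameter greater than $\epsilon$;*
- *any two points are separated by a finite union of members of $\mathcal A$;*
- *the stabilizer of each $A\in\mathcal A$ acts on $A$ as a convergence group.*

*Then $G$ is isomorphic to a Kleinian group.*

Theorems A and C are independent of [O], which is used as a black box in Theorem B and Corollary D. We do not treat groups with torsion, and Theorem B does not supply the monotone map of spheres. The group in Theorem C is infinitely generated. The case of arbitrary finitely generated groups remains open, but Proposition 7.1 extends Theorems A and B to those for which $\mathbb QG$ embeds in a division ring.

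To prove Theorem A, we construct a free proper action of $G$ on a 5-manifold, modelled on the geodesic flow. Alexander duality shows that the ends of the quotient have surface groups as stabilizers, following the idea of Kapovich and Kleiner's coarse Scott core theorem [KK]. A counting lemma for convergence groups and the nonamenability of these surface groups then give a linear isoperimetric inequality.

## 2. Results that we use

**(R1) Convergence groups** [B2, T]. A convergence group on $S^2$ is countable and acts properly on distinct triples. A point $p$ is *conical* if there is a sequence $g_n$ collapsing to some $s$, with repeller $p$, such that $g_np$ converges to a point other than $s$.

Suppose the group is torsion-free and preserves orientation. A subgroup isomorphic to $\mathbb Z^2$ fixes a unique point $p$. This point is not conical, and its stabilizer acts properly on $S^2-\{p\}$. The quotient is therefore a torus and the stabilizer is $\mathbb Z^2$. In particular, a subgroup that is virtually $\mathbb Z^2$ is $\mathbb Z^2$. If every point is conical or fixed by a $\mathbb Z^2$, then the group is toral and $S^2$ is its Bowditch boundary [B1, T, Y].

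**(R2) Duality** [BE]. Let $R$ be $\mathbb Z$ or $\mathbb Q$. For a set $\mathcal E$, let $\Delta(\mathcal E)$ be the kernel of the augmentation $R\mathcal E\to R$. Suppose that $\Gamma$ is a 2-dimensional duality group over $R$ with dualizing module $\Delta(\mathcal E)$, where $\mathcal E$ is a $\Gamma$-set. Then $(\Gamma,\mathcal E)$ is an orientable $PD(3)$ pair over $R$. There are finitely many orbits in $\mathcal E$, and the stabilizers are orientable $PD(2)$ groups over $R$.

The argument is the same over both rings. The two cap products with the fundamental class are transposes of one another, so both are isomorphisms, and the five lemma gives duality for the stabilizers.

Amalgamating two orientable $PD(3)$ pairs along a boundary subgroup gives another such pair. A $PD(2)$ group over $\mathbb Z$ is a closed surface group [EL], and one over $\mathbb Q$ is virtually a closed surface group [B3].

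**(R3) Relative hyperbolicity.** A graph is *fine* if each edge lies in finitely many circuits of each length. Suppose that a group acts on a connected fine hyperbolic graph with finitely many edge orbits, finite edge stabilizers and finitely generated vertex stabilizers. Then it is hyperbolic relative to its infinite vertex stabilizers [B4].

If $B$ is hyperbolic relative to $P$, and $P$ embeds in a finitely generated group $A$, then $A*_PB$ is hyperbolic relative to $A$ [D2, Theorem 0.1]. Relative hyperbolicity is transitive [DS, Corollary 1.14]. Toral groups have finite classifying spaces [D1].

If a toral group and its peripheral subgroups form an orientable $PD(3)$ pair over $\mathbb Z$, then its Bowditch boundary is $S^2$ and the action preserves orientation [BM, Be, MW, TW].

**(R4) Bonk's criterion** [Bo]. A *$t$-detour* is a path that misses the $t$-ball about some point of a geodesic joining its endpoints. A geodesic space is hyperbolic if the infimal length of a $t$-detour, divided by $t$, tends to infinity.

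**(R5) Cannon's conjecture** ([O], with [GMS, Corollary 1.4]). A toral group with Bowditch boundary $S^2$ is isomorphic to a lattice in $\operatorname{Isom}\mathbb H^3$. Its boundary is then equivariantly homeomorphic to $\partial\mathbb H^3$, so the lattice lies in $\mathrm{PSL}_2(\mathbb C)$ if the boundary action preserves orientation.

## 3. A flow space

In Sections 3–7, $G$ is a torsion-free convergence group of orientation-preserving homeomorphisms of the unit sphere $S\subset\mathbb R^3$. We regard the open unit ball $\mathbb B$ as the Poincaré model. Distances $|x-y|$ and open balls $B(s,r)$ are Euclidean.

Put $F=\mathbb B\times S$, with projection $\pi:F\to\mathbb B$. We write $(x,a)=[a,b,t]$ if $x$ lies on the geodesic from $a$ to $b$, at signed hyperbolic distance $t$ from the point nearest the origin. These are global coordinates on $F$, with $a\ne b$ in $S$ and $t\in\mathbb R$.

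**Proposition 3.1.** *There is a continuous function $\tau$, with $\tau(\mathrm{id},a,b)=0$, such that the lifts*
$$\hat\varphi[a,b,t]=[\varphi a,\ \varphi b,\ t+\tau(\varphi,a,b)],\qquad \varphi\in\operatorname{Homeo}^+(S),$$
*have the following properties.*

(a) *$\widehat{g\varphi}=\hat g\hat\varphi$ for $g\in G$.*

(b) *If $\pi v_n\to s\in S$, then $\pi\hat\varphi v_n\to\varphi s$.*

(c) *If $\varphi_n$ collapses to $s$, then $\pi\hat\varphi_n\to s$ uniformly on compact subsets of $F$.*

*Proof.* A *box* in the space of distinct triples is a product of three open discs with disjoint closures. By properness, there are boxes $A_k\times B_k\times C_k$ whose $G$-translates form a locally finite family, and compact sub-boxes whose translates still cover.

Choose a continuous function $w_k\ge0$ supported in $A_k\times B_k$ and equal to 1 on the first two factors of the sub-box. Let $m_k$ be normalized area on $C_k$. Define
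$$\mu_{ab}=\sum_{g\in G}\sum_k w_k(g^{-1}a,g^{-1}b)\,g_*m_k .$$
This is a Radon measure of full support on $S-\{a,b\}$. It depends continuously on $(a,b)$, and $g_*\mu_{ab}=\mu_{ga,gb}$.

Every punctured neighbourhood of $a$ or $b$ has infinite mass. To see this for $b$, let $x_i\to b$, and choose translated sub-boxes containing $(a,b,x_i)$. Infinitely many different boxes occur. By local finiteness, the third factors of all but finitely many of them miss a given small circle about $b$. Being connected, infinitely many of these factors lie inside the circle, and each contributes mass 1.

Fix a continuous $\chi:[0,\infty]\to[0,1]$ that equals 1 on $[0,\frac12]$, equals 0 on $[2,\infty]$, and decreases strictly in between. Put
$$f_{ab}(x)=\chi\Big(\frac{|x-a|}{|x-b|}\Big),\qquad 
\tau(\varphi,a,b)=\int\big(f_{ab}\circ\varphi^{-1}-f_{\varphi a,\varphi b}\big)\,d\mu_{\varphi a,\varphi b}.$$
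The integrand vanishes near $\varphi a$ and $\varphi b$, locally uniformly in the parameters, so $\tau$ is continuous. Equivariance of $\mu$ gives $\tau(g\varphi,a,b)=\tau(\varphi,a,b)+\tau(g,\varphi a,\varphi b)$, which is (a).

For (b), write $v_n=[a_n,b_n,t_n]$ and pass to a subsequence with $(a_n,b_n)\to(a,b)$. If $a=b$, then both equal $s$, and the image geodesics shrink to $\varphi s$. If $a\neq b$, then $t_n\to\pm\infty$ while $\tau(\varphi,a_n,b_n)$ stays bounded, and the conclusion again follows.

For (c), let $r$ be the repeller. We may assume that $[a_n,b_n,t_n]\to[a,b,t]\in F$ and $(\varphi_na_n,\varphi_nb_n)\to(a',b')$. One of $a,b$ differs from $r$, so one of $a',b'$ equals $s$. If both do, we are done.

Suppose that $a'\ne s=b'$. Then $a=r$. For large $n$, the function $f_{a_nb_n}\circ\varphi_n^{-1}$ equals 1 outside any prescribed neighbourhood $U$ of $s$, while $f_{\varphi_na_n,\varphi_nb_n}$ vanishes on a fixed neighbourhood $U_0$ of $s$. For $U\subset U_0$, the integrand is therefore nonnegative and equals 1 on $U_0-U$. Since $\mu_{a's}(U_0-\{s\})=\infty$, we get $\tau(\varphi_n,a_n,b_n)\to+\infty$, as required. The other case is symmetric. ∎

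By (a) and (c), $G$ acts properly, hence freely, on the 5-manifold $F$. It preserves orientation. We write $gv$ for $\hat gv$.

### Cusps

Let $T\cong\mathbb Z^2$ be a subgroup of $G$ with fixed point $p$. Identify $\mathbb B$ with upper half-space. By (R1), there is $\theta\in\operatorname{Homeo}^+(S)$ such that $\theta(\infty)=p$ and $\theta^{-1}T\theta$ is a lattice of translations. Let $0$ denote the centre of $\mathbb B$, and define $\Psi:F\to F$ by
$$\Psi(m0,ma)=\widehat{\theta m}\,(0,a),\qquad m\in\mathrm{PSL}_2(\mathbb C).$$
This is well defined because the family $f_{ab}$ is equivariant under rotations. By (a), $\Psi$ intertwines the translation lattice with $T$. It covers $\theta$ in the second coordinate.

The map $\Psi$ sends each line $[a,b,\mathbb R]$ into $[\theta a,\theta b,\mathbb R]$. On that line it is strictly increasing, because $\chi$ is decreasing and $\mu$ has full support. It is onto by (c). Thus $\Psi$ is a continuous bijection of a manifold, hence a homeomorphism. Put
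$$Y_N=\Psi\big(\{\text{height}\ge N\}\times S\big).$$

**Lemma 3.2.** *For each $\delta>0$ there is $N$ such that $\pi(gY_N)\subset B(gp,\delta)$ for all $g\in G$. In particular, if $L\subset F$ is compact, then $Y_N$ misses $GL$ for large $N$.*

*Proof.* Otherwise there are $g_n\in G$ and $v_n\in Y_n$ with $|\pi g_nv_n-g_np|\ge\delta$. Assume $g_np\to s$, and fix $x\ne s$. Replacing $(g_n,v_n)$ by $(g_nt_n,t_n^{-1}v_n)$ for suitable $t_n\in T$, we may assume that $g_n^{-1}x$ stays in a compact subset of $S-\{p\}$.

Pass to a subsequence along which $g_n$ is constant or collapses. In the second case the repeller is not $p$, since otherwise $g_n$ would collapse to $x$ and $p$ would be conical. So in both cases $g_ny_n\to s$ whenever $y_n\to p$.

Write $v_n=\widehat{\theta m_n}(0,a_n)$. The height of $m_n0$ tends to infinity, so a subsequence of $m_n$ collapses to $\infty$. Then $g_n\theta m_n$ collapses to $s$. By (a) and (c), $\pi g_nv_n\to s$, a contradiction. ∎

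### An intersection pairing

Let $\Sigma$ be the convex set of continuous maps $S\to\mathbb B$, with the uniform topology. We call its elements *sections* and identify them with their graphs in $F$. Then $G$ acts on $\Sigma$ as a group of covering transformations. For $A\subset\Sigma$, let $\operatorname{gr}A\subset F$ be the union of the graphs.

The set $\{(v,x)\in F\times\Sigma: v\in x\}$ is the image of an invariant cross-section of the oriented $\mathbb B$-bundle $F\times\Sigma\to S\times\Sigma$. Represent the Thom class of the quotient bundle by a relative singular 3-cocycle, and let $U$ be its pullback. For singular chains $\sigma$ in $F$ and $c$ in $\Sigma$ of total dimension 3, put
$$\langle\sigma,c\rangle=U(\sigma\times c).$$
This pairing is $G$-invariant, and it vanishes if $\sigma$ misses the graphs of the sections in $c$. Since $U$ is a cocycle, a point pairs trivially with every 3-dimensional boundary, and
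$$\langle\sigma,\partial b\rangle=\langle\partial\sigma,b\rangle\qquad(\dim\sigma=1,\ \dim b=3).\tag{1}$$

The diagonal of $F=\mathbb B\times S$ is the product of the diagonals of $\mathbb B$ and $S$. Hence, up to a fixed sign, $\langle\sigma,c\rangle$ is the intersection number in $F$ of $\sigma$ with the evaluation of $c\times S$, whenever that number is defined.

## 4. The ends of the quotient

Let $\Gamma\le G$ and $W=F/\Gamma$. Let $E$ be a countable contractible free $\Gamma$-complex. By convexity there is an equivariant map $\psi:E\to\Sigma$. It is unique up to equivariant homotopy and can be prescribed on any invariant subcomplex. Evaluation gives an equivariant homotopy equivalence
$$\operatorname{ev}:E\times S\to F.$$

**Lemma 4.1.** *If $W$ is noncompact, then $\operatorname{cd}_{\mathbb Q}\Gamma\le2$. If also $\operatorname{cd}_{\mathbb Z}\Gamma<\infty$, then $\operatorname{cd}_{\mathbb Z}\Gamma\le2$.*

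*Proof.* The manifold $W$ is homotopy equivalent to an oriented 2-sphere bundle over $E/\Gamma$. The Euler class of this bundle has odd degree, so it is killed by 2. For every module $A$ we have the Gysin sequence
$$H^{k+2}(W;A)\to H^k(\Gamma;A)\to H^{k+3}(\Gamma;A),$$
whose second map is multiplication by the Euler class. The first group vanishes for $k\ge3$, because $W$ is a connected open 5-manifold. Both statements follow. ∎

For the rest of Sections 4 and 6, **assume that $\Gamma$ is one-ended, of type $FP_2$ over $\mathbb Q$, and not $\mathbb Z^2$.** Until Proposition 4.4, assume also that $W$ is noncompact. Then $\Gamma$ is of type $FP$ over $\mathbb Q$.

Exhaust $W$ by compact sets, and let $Q_1\subset Q_2\subset\cdots$ be their preimages in $F$. Put
$$\mathcal E=\varprojlim\pi_0(F-Q_j).$$
For $e\in\mathcal E$, let $e_j$ be the corresponding component of $F-Q_j$, and let $\Gamma_e$ be the stabilizer of $e$.

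**Proposition 4.2.** *Let $R$ be $\mathbb Q$ or $\mathbb Z$, and suppose that $\Gamma$ is of type $FP$ over $R$.*

1. *The map $e\mapsto e_j$ is injective for large $j$. For each $j$ there is $k$ such that every component of $F-Q_k$ lies in some $e_j$.*
2. *There is an isomorphism of $R\Gamma$-modules $\Delta(\mathcal E)\cong H^2(\Gamma;R\Gamma)$.*
3. *Let $K$ be a free cocompact simplicial $\Gamma$-complex and $\psi:K\to\Sigma$ an equivariant map. Let $\sigma$ be a path from $e_j$ to $e'_j$, where both components miss $\operatorname{gr}\psi(K)$. Then the image of $e'-e$ in $H^2_c(K;R)$ is represented by the cocycle $I_\sigma(c)=\langle\sigma,\psi c\rangle$.*

*Proof.* Alexander duality, with Čech cohomology, gives
$$\tilde H_0(F-Q_j)\cong H_1(F,F-Q_j)\cong H^4_c(Q_j).$$
Exhaust $E$ by cocompact subcomplexes $E_j$. Equivariant maps and homotopies carry cocompact sets properly into cocompact sets. So $\operatorname{ev}$ induces a pro-isomorphism between the inverse systems $H_c^4(Q_j)$ and $H^4_c(E_j\times S)$. Integration over $S$ gives equivariant exact sequences
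$$0\to H^4_c(E_j)\to H^4_c(E_j\times S)\to H^2_c(E_j)\to0 .$$

The complex $C_*(E)$ is chain homotopy equivalent to a finite complex of finitely generated projective modules. Hence the system $H^k_c(E_j)$ is pro-isomorphic to the constant system $H^k(\Gamma;R\Gamma)$, which vanishes for $k=4$ by Lemma 4.1.

Put $X_j=\pi_0(F-Q_j)$. We have shown that the system $\Delta(X_j)$ is pro-isomorphic to the constant system $H^2(\Gamma;R\Gamma)$. Nested nonempty sets with the same $\Delta$ are equal. So the images of $X_k$ in $X_j$ stabilize to a set $X'_j$. For large $j$, the surjection $X'_{j+1}\to X'_j$ induces an isomorphism on $\Delta$ and is therefore a bijection. This proves (1) and (2).

For (3), take $E\supset K$. The isomorphism just constructed sends a path to its intersection numbers with the chains $\operatorname{ev}(c\times S)$. We choose its sign to agree with the pairing. ∎

Since $\Gamma$ is one-ended, it is a 2-dimensional duality group over $\mathbb Q$ with dualizing module $\Delta(\mathcal E)$. By (R1) and (R2), $\mathcal E$ has finitely many orbits, and $\mathcal E=\mathcal E_0\sqcup\mathcal E_1$, where:

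- $\Gamma_e\cong\mathbb Z^2$ for $e\in\mathcal E_0$;
- $\Gamma_e$ is virtually a closed hyperbolic surface group for $e\in\mathcal E_1$.

For $e\in\mathcal E_0$, let $p_e$ and $Y_N(e)$ be the fixed point and the sets of Lemma 3.2 for $T=\Gamma_e$, chosen equivariantly in $e$.

**Lemma 4.3.** *Let $e\in\mathcal E_0$. Each $e_j$ contains some $Y_N(e)$, and each $Y_N(e)$ contains some $e_j$.*

*Proof.* The sets $Y_N(e)$ are connected and eventually miss each $Q_j$. So they determine a point $e'\in\mathcal E$ fixed by $T=\Gamma_e$.

Suppose that $e'\ne e$. Then $\mathbb Q(e'-e)$ is a trivial direct summand of the $T$-module $\Delta(\mathcal E)$. Shapiro's lemma and duality give
$$0\ne H_2(T;\Delta(\mathcal E))\cong H^0(\Gamma;\mathbb Q[\Gamma/T]).$$
So $T$ has finite index and $\Gamma\cong\mathbb Z^2$, a contradiction. This proves the first statement.

The frontier of $Y_N(e)$ is $T$-cocompact, so it lies in $Q_j$ for large $j$. The second statement follows. ∎

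**Proposition 4.4.** *Suppose that $W$ is compact or that $\mathcal E_1=\emptyset$. Then $\Gamma$ is toral with Bowditch boundary $S$, and it has finite index in $G$.*

*Proof.* Fix $v\in F$, and choose $N$ so that $Gv$ misses every $Y_N(e)$. By Proposition 4.2(1) and Lemma 4.3, there is a $\Gamma$-cocompact set $Q$ each of whose complementary components lies in some $Y_N(e)$. If $W$ is compact, take $Q=F$. The closed discrete orbit $Gv$ lies in $Q$, so $[G:\Gamma]<\infty$.

Let $b\in S$, and consider a ray $[a,b,t]$ with $t\to+\infty$. If it eventually avoids $Q$, it eventually lies in one $Y_N(e)$. By Lemma 3.2 and Proposition 3.1(c), $\pi Y_N(e)$ accumulates on $S$ only at $p_e$. Hence $b=p_e$.

Otherwise there are $t_n\to\infty$ and distinct $g_n\in\Gamma$ such that $g_n^{-1}[a,b,t_n]$ converges in $F$. By Proposition 3.1(c), a subsequence of $g_n$ collapses to $b$. Then $g_n^{-1}$ has repeller $b$, while $g_n^{-1}a$ and $g_n^{-1}b$ have distinct limits. So $b$ is conical. Now apply (R1). ∎

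## 5. A counting lemma

**Lemma 5.1.** *For each $\eta>0$ there is $M$ with the following property. If $A\subset S$ is finite, then at most $M|A|$ elements $g\in G$ are such that $g^{-1}A$ contains three points at pairwise distance at least $\eta$.*

The proof uses a Behrstock-type inequality and an ordering argument in the spirit of [BBF].

*Proof.* Assume $\eta\le 2$ and put $\epsilon=\eta/12$. Fix $v_0\in F$. For $k\in G$, let $k^+$ be a point of $S$ nearest to $\pi kv_0$. By Proposition 3.1(c), there is a finite symmetric set $\Omega\subset G$ containing 1 such that, for $k\notin\Omega$ and $y\in S$,
$$|y-(k^{-1})^+|<\epsilon/2\quad\text{or}\quad|ky-k^+|<\epsilon/2.\tag{2}$$
We can colour $G$ with $|\Omega|$ colours so that $g^{-1}h\notin\Omega$ for distinct $g,h$ of the same colour. It suffices to show that a finite set $V$ of elements of one colour, each as in the statement, has $|V|\le|A|$.

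For $g\in V$, define a pseudometric on $S\sqcup(V-\{g\})$ by $d_g(x,y)=|g^{-1}x-g^{-1}y|$, reading $(g^{-1}h)^+$ for $g^{-1}h$ when $h\in V$. We claim that, for distinct $g,h\in V$ and $x\ne g,h$,
$$\min\{d_g(x,h),\,d_h(x,g)\}<\epsilon.\tag{3}$$
For $x\in S$ this is (2), even with $\epsilon/2$ in place of $\epsilon$. For $x\in V$, take $y_1,y_2,y_3\in S$ at pairwise distance at least $\epsilon$. By (2), $d_g(xy_i,x)<\epsilon/2$ for at least two values of $i$, and likewise for $d_h$. Some $i$ works for both, and (3) follows from the inequality for $xy_i$.

Fix $o\in S$, and let $O_g$ be the closed disc $\{x\in S:d_g(x,o)\ge2\epsilon\}$. Suppose that $d_h(g,o)\ge3\epsilon$. Then $d_g(h,o)<\epsilon$ by (3). For $x\in O_g$ we get in turn
$$d_g(x,h)>\epsilon,\qquad d_h(x,g)<\epsilon,\qquad d_h(x,o)>2\epsilon.$$
Thus $O_g\subsetneq O_h$. Choose a linear order on $V$ extending strict inclusion of these discs. Then
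$$h<g\ \Longrightarrow\ d_h(g,o)<3\epsilon.\tag{4}$$
Place the points of $A$ below all of $V$. For $x\in A\sqcup V$, let $P(x)$ be the least $g\in V$ with $g>x$ and $d_g(x,o)\ge5\epsilon$, if there is one.

Given $a\in A$, form the chain $x_0=a$, $x_{i+1}=P(x_i)$. We show by induction that
$$d_g(a,x_i)<\epsilon\quad\text{for all }g\in V\text{ with }g>x_i.\tag{5}$$
This is trivial for $i=0$. If it holds for $i$ and $h=x_{i+1}$, then $d_h(a,o)>4\epsilon$. For $g>h$, (4) gives $d_h(a,g)>\epsilon$, and (3) gives $d_g(a,h)<\epsilon$.

Now suppose that $d_g(a,o)\ge6\epsilon$, and let $x_i$ be the last term of the chain below $g$. By (5), $d_g(x_i,o)>5\epsilon$, so $P(x_i)=g$.

Each $g\in V$ has two such points $a,a'\in A$ with $d_g(a,a')\ge12\epsilon$. By (5), they give two distinct preimages of $g$ under $P$. Hence $2|V|\le|A|+|V|$. ∎

## 6. The isoperimetric inequality

**Theorem 6.1.** *If $W$ is noncompact and $\mathcal E_1\ne\emptyset$, then $\Gamma$ is hyperbolic relative to the subgroups $\Gamma_e$, $e\in\mathcal E_0$.*

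Chains in this section have rational coefficients.

### Step 1. A complex and a test graph

Choose a connected free cocompact simplicial $\Gamma$-complex $K_0$ with $H_1(K_0)=0$. We may assume that it contains an equivariant family of disjoint planes indexed by $\mathcal E_0$, with $\Gamma_e$ acting on its plane by translations. To arrange this, add finitely many orbits of 2-cells and then mapping cylinders.

Form $K$ by attaching a collar $\mathbb R^2\times[0,1]$ to each plane along $\mathbb R^2\times\{0\}$. Let $\Pi_e=\mathbb R^2\times\{1\}$ be the free side of the collar, and put $\Pi=\bigcup\Pi_e$.

For $N>1$, define an equivariant map $\psi_N:K\to\Sigma$ as follows. On a collar, send $(u,t)$ to the section $\Psi(\{x\}\times S)$, where $x$ is the point of height $1+t(N-1)$ above $u$. On $K_0$, use an extension independent of $N$. Then $\operatorname{gr}\psi_N(K)$ lies in the union of a fixed cocompact set and the sets $Y_1(e)$. By Proposition 4.2(1) and Lemma 4.3, we can fix $j$ such that
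$$e_j\cap\operatorname{gr}\psi_N(K)=\emptyset\qquad\text{for all }e\in\mathcal E_1\text{ and all }N.\tag{6}$$

For each $e\in\mathcal E_1$, map a Cayley graph $\Lambda_e$ of $\Gamma_e$ into $e_j$, making all choices equivariantly. Add finitely many orbits of edges to $\bigsqcup\Lambda_e$. This gives a connected free cocompact $\Gamma$-graph $\Lambda$ with an equivariant map to $F$.

We now fix constants.

1. Choose a compact $L\subset F$ such that, for each vertex $v$ of $\Lambda$, the edges at $v$ lie in $g_vL$ for some $g_v\in\Gamma$. The map $v\mapsto g_v$ has fibres of bounded size.
2. Choose $\rho>0$ such that $\pi L$ is at distance more than $3\rho$ from $S$.
3. For $s\in S$, let $\Sigma(s,r)$ be the convex set of sections with values in $B(s,r)$. By Proposition 3.1(b) and compactness, choose $\eta<\rho$ such that $g\Sigma(s,\eta)\subset\Sigma(gs,\rho)$ for all $s$ and for the finitely many $g$ with $gL\cap L\ne\emptyset$.
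4. Put $\delta=\eta/8$. Choose $N$ as in Lemma 3.2, and so large that the sets $Y_N(e)$ miss $\Lambda$ and each contains components $e'_k$ for no end $e'\ne e$.

Write $\psi=\psi_N$. For each edge $\sigma$ of $\Lambda$, the 2-cochain $I_\sigma(c)=\langle\sigma,\psi c\rangle$ on $K$ is finitely supported and vanishes on $\Pi$.

### Step 2. A filling meets few test edges

**Lemma 6.2.** *Let $z$ be a closed path in $K$ made of $n\ge1$ edges outside $\Pi$ and at most $n$ paths in $\Pi$. If $\partial c=z$, then $I_\sigma(c)\ne0$ for only $O(n)$ edges $\sigma$ of $\Lambda$. The implied constant is independent of $z$ and $c$.*

*Proof.* Call $g\in\Gamma$ *blind* if $g^{-1}\psi(z)\subset\Sigma(s,\eta)$ for some $s\in S$. Call a vertex $v$ of $\Lambda$ blind if $g_v$ is.

*Only $O(n)$ vertices are not blind.* There is a fixed compact $L'\subset F$ such that the graphs of the sections on the $i$-th edge of $z$ lie in a translate $h_iL'$. Fix distinct $y_1,y_2\in S$. By Proposition 3.1(c), for all but finitely many $h$, the set $\pi(hL')$ lies in $B(hy_1,\delta)$ or in $B(hy_2,\delta)$.

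Let $A$ consist of the points $h_iy_1,h_iy_2$ and the points $p_e$ for the planes $\Pi_e$ visited by $z$. Then $|A|\le3n$. By the preceding paragraph and Lemma 3.2, the connected set
$$Z_g=\pi\big(g^{-1}\operatorname{gr}\psi(z)\big)$$
lies in the $\delta$-neighbourhood of $g^{-1}A$, except for $O(n)$ elements $g$.

Suppose that $g$ is neither exceptional nor blind. Choose $s\in g^{-1}A$ within $\delta$ of $Z_g$. By connectedness, $Z_g$ contains points at distances $\eta/2$ and $\eta$ from $s$. So $g^{-1}A$ contains three points at pairwise distance at least $\eta/2-2\delta=\eta/4$. By Lemma 5.1, there are $O(n)$ such $g$.

*A potential on the blind vertices.* For each blind vertex $v$, choose $s_v$ with $\psi(z)\subset g_v\Sigma(s_v,\eta)$. Choose a 2-chain $c_v$ in this contractible set with $\partial c_v=\psi z$. Then choose a 3-chain $b_v$ in $\Sigma$ with $\partial b_v=\psi c-c_v$. Put
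$$u(v)=\langle v,b_v\rangle,$$
and put $u=0$ at the other vertices. By Proposition 3.1(c), we can take $c_v=\psi c$ and $b_v=0$ for all but finitely many $v$. So $u$ is finitely supported.

Let $\sigma$ be an edge from $v$ to $w$, both blind. We claim that
$$I_\sigma(c)=u(w)-u(v).\tag{7}$$
By the choice of $\eta$, we have $g_w\Sigma(s_w,\eta)\subset g_v\Sigma(s,\rho)$ for some $s$. This set meets $g_v\Sigma(s_v,\eta)$. So $c_v$ and $c_w$ both lie in the contractible set $g_v\Sigma(s,3\rho)$, whose sections miss $g_vL\supset\sigma$. Write $c_v-c_w=\partial b$ in that set. Then $\langle\sigma,c_v\rangle=0$ and $\langle w,b\rangle=0$.

The cycle $b_v-b_w+b$ bounds in $\Sigma$, so $\langle w,b_v\rangle=\langle w,b_w\rangle$. Now (1) gives
$$I_\sigma(c)=\langle\sigma,\partial b_v\rangle=\langle w,b_v\rangle-\langle v,b_v\rangle=u(w)-u(v).$$

*Nonamenability.* By (6), $I_\sigma(c)=0$ for every edge $\sigma$ of every $\Lambda_e$. By (7), each such edge with exactly one endpoint in $\operatorname{supp}u$ has an endpoint that is not blind. There are $O(n)$ of these edges.

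The $\Lambda_e$ are Cayley graphs of nonamenable groups, and they fall into finitely many isomorphism types. Hence $|\operatorname{supp}u|=O(n)$. The lemma follows from (7). ∎

### Step 3. The test edges control a filling

Let $X$ be obtained from $K$ by collapsing each $\Pi_e$ to a vertex. Then $Z_1(X)=Z_1(K)/Z_1(\Pi)$ and $H_1(X)=0$.

**Lemma 6.3.** *Every closed edge path of length $n$ in $X$ bounds a 2-chain supported on $O(n)$ cells.*

*Proof.* Call a 2-cochain on $K$ *admissible* if it is finitely supported and vanishes on $Z_2(K)$. Since $K$ is connected and $H_1(K)=0$, the group $H^2(\Gamma;\mathbb Q\Gamma)=\Delta(\mathcal E)$ consists of admissible cochains modulo coboundaries of finitely supported 1-cochains.

Evaluation identifies $\Pi_e\times S$ with the frontier of $Y_N(e)$. This hypersurface separates the end $e$ from all the others. By Proposition 4.2(3), the restriction map
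$$\Delta(\mathcal E)\longrightarrow H^2_c(\Pi)\cong\mathbb Q\mathcal E_0\tag{8}$$
is therefore the coordinate projection, once the planes are suitably oriented. Its kernel is $\Delta(\mathcal E_1)$. It is onto because $\mathcal E_1\ne\emptyset$.

By surjectivity, every finitely supported 2-cochain on $\Pi$ extends to an admissible one. Applying this to the coordinates of the finitely generated free module $C_2(\Pi)\cong Z_1(\Pi)$ gives an equivariant retraction $Z_1(K)\to Z_1(\Pi)$. The module $Z_1(K)$ is projective by Lemma 4.1. So $Z_1(X)$ is projective, and there is an equivariant linear section $\phi:Z_1(X)\to C_2(X)$ of the boundary map.

Let $t$ be one of finitely many orbit representatives of 2-cells of $X$. For $c\in C_2(K)$, let $f_t(c)$ be the coefficient of $t$ in $\phi(\partial c)$, where $\partial c$ is taken in $Z_1(X)$. Then $f_t$ is admissible and vanishes on $\Pi$. So its class lies in $\Delta(\mathcal E_1)$. Since $\Lambda$ is connected, Proposition 4.2(3) gives
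$$f_t(c)=I_{\beta_t}(c)+u_t(\partial c)$$
for some finite 1-chain $\beta_t$ in $\Lambda$ and some finitely supported 1-cochain $u_t$ on $K$. The restriction of $u_t$ to $\Pi$ is a cocycle. As $H^1_c(\Pi)=0$, we may subtract a coboundary and assume that $u_t$ vanishes on $\Pi$.

Lift the given path to a path $z$ as in Lemma 6.2, and choose $c$ with $\partial c=z$. The coefficient of $gt$ in $\phi(z)$ is
$$I_{g\beta_t}(c)+u_t(g^{-1}z).$$
The first term is nonzero for $O(n)$ elements $g$, by Lemma 6.2. So is the second, because $z$ has $n$ edges outside $\Pi$. ∎

### Step 4. Fineness and hyperbolicity

The remaining arguments are standard; compare [MP, KiK].

Fix an edge of $X$ and a circuit of length $n$ through it. Take a filling with $O(n)$ cells, and divide these cells into classes connected through shared edges. The boundary of the class meeting the fixed edge is a nonzero cycle supported on the circuit. So it involves every edge of the circuit. Each edge of $X$ lies in finitely many 2-cells, so there are finitely many possibilities for this class. Hence $X^{(1)}$ is fine.

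For hyperbolicity, consider a $3m$-detour about a point $x$ of a geodesic. Up to bounded errors, we may work with edge paths and vertices. Divide the loop formed by the detour and the geodesic into four consecutive arcs:

- $\alpha_1$ is the segment of the geodesic of radius $m$ about $x$;
- $\alpha_2$ and $\alpha_4$ are the adjacent segments of length $m$;
- $\alpha_3$ is the rest.

Opposite arcs are at distance at least $m$. Map $X^{(1)}$ to the plane by $y\mapsto(d(y,\alpha_1),d(y,\alpha_2))$, and extend over 2-cells by coning. Each 2-cell has image of bounded diameter. The loop winds once about every point of $(0,m)^2$, so the support of any filling covers this square.

By Lemma 6.3, the loop has length at least a constant times $m^2$. So does the detour. By (R4), $X^{(1)}$ is hyperbolic.

The action on $X^{(1)}$ has trivial edge stabilizers and finitely many edge orbits. Its nontrivial vertex stabilizers are the $\Gamma_e$ with $e\in\mathcal E_0$. Theorem 6.1 follows from (R3). ∎

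## 7. Proofs of Theorems A and B

*Proof of Theorem A.* By the theorems of Grushko and Stallings, $G$ is a free product of finitely many infinite cyclic and one-ended groups. The factors are retracts, so they are of type $FP_2$ over $\mathbb Q$. Each is toral, by Proposition 4.4 and Theorem 6.1. Hence $G$ is toral.

Let $\Gamma$ be a one-ended factor other than $\mathbb Z^2$. If Proposition 4.4 applies, then $\Gamma$ itself has boundary $S^2$. It also has finite index in $G$, so it equals $G$.

Otherwise Theorem 6.1 applies, and $\Gamma$ has a finite classifying space by (R3). Proposition 4.2 now holds over $\mathbb Z$. So $(\Gamma,\mathcal E)$ is an orientable $PD(3)$ pair over $\mathbb Z$, and its boundary subgroups are closed orientable surface groups.

For each orbit representative $e\in\mathcal E_1$, choose a compact orientable hyperbolic 3-manifold $M_e$ with connected totally geodesic boundary and $\pi_1\partial M_e\cong\Gamma_e$. Such manifolds exist for every genus at least two [PZ]. The boundary subgroup is malnormal and quasiconvex, so $\pi_1M_e$ is hyperbolic relative to it [B4, Theorem 7.11].

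Let $\hat\Gamma$ be obtained by successively amalgamating the groups $\pi_1M_e$ to $\Gamma$ along the $\Gamma_e$. By (R3), $\hat\Gamma$ is hyperbolic relative to $\Gamma$, and hence relative to the $\Gamma_e$ with $e\in\mathcal E_0$. This step does not require the amalgamated subgroups to be quasiconvex in $\Gamma$.

By (R2), $\hat\Gamma$ and these peripheral subgroups form an orientable $PD(3)$ pair. So $\hat\Gamma$ is toral with Bowditch boundary $S^2$, and it preserves the orientation of that boundary. It contains $\Gamma$ with infinite index. ∎

*Proof of Theorem B.* If Proposition 4.4 applies to some factor, then $G$ is isomorphic to a lattice in $\mathrm{PSL}_2(\mathbb C)$ by (R5).

Otherwise, by (R5), each factor is $\mathbb Z$, $\mathbb Z^2$, or a finitely generated subgroup of infinite index in a lattice. By Scott's core theorem and Thurston's hyperbolization theorem, each factor is isomorphic to a geometrically finite Kleinian group with nonempty domain of discontinuity. Klein's combination theorem realizes their free product as a geometrically finite Kleinian group. ∎

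**Proposition 7.1.** *If $G$ is finitely generated and $\mathbb QG$ embeds in a division ring $\mathcal D$, then $G$ is of type $FP_2$ over $\mathbb Q$. So Theorems A and B apply to $G$.*

*Proof.* We may assume that $G\ne1$ and that $W=F/G$ is noncompact. The Gysin sequence and Poincaré duality embed $H_2(G;\mathcal D)$ in $H_4(W;\mathcal D)\cong H^1_c(W;\mathcal D)$.

Let $O$ be an unbounded component of the complement of a compact set in $W$. Then $\pi_1O$ has nontrivial image in $G$, since otherwise its disjoint lifts would give $F$ more than one end. A nontrivial element of $G$ fixes no nonzero element of $\mathcal D$, so $H^0(O;\mathcal D)=0$. Hence $H^1_c(W;\mathcal D)$ embeds in $H^1(W;\mathcal D)=H^1(G;\mathcal D)$, which is finite-dimensional.

We finish as in [JL]. Let $Z$ be the module of rational cycles of a Cayley graph. Since $H_2(G;\mathcal D)$ is finite-dimensional, so is $\mathcal D\otimes_{\mathbb QG}Z$. By Lemma 4.1, $Z$ is a direct summand of a free module. Finitely many elements of $Z$ span $\mathcal D\otimes Z$, and they involve finitely many coordinates. Since $\mathbb QG\subset\mathcal D$, all other coordinates vanish on $Z$. So $Z$ is a summand of a finitely generated free module. ∎

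## 8. Proof of Theorem C

The group is the fundamental group of a book of surfaces with infinitely many pages. In $\mathbb H^3$ only a limited number of pages of each genus can share a binding, whereas homeomorphisms can squeeze the pages into arbitrarily thin sectors. For other locally Kleinian groups that are not Kleinian, see Cremaschi [Cr].

### The pages

Put $\beta(z)=2iz$ and $\gamma=\beta^4$, so that $\gamma(z)=16z$.

There are compact orientable hyperbolic surfaces with connected geodesic boundary of length $\log16$ and arbitrarily wide boundary collars. To construct one, start with a simple closed geodesic of this length on a closed surface. By separability of cyclic subgroups, pass to a finite cover where it has a degree-one lift with a wide collar. Cut along this lift and keep one component. If there is a second boundary curve, cap it with a one-holed torus.

Choose a sequence of such surfaces, of genera $n_k$, whose collar widths tend to infinity. Then $n_k\to\infty$. Uniformize them by groups $\Phi_k<\mathrm{PSL}_2(\mathbb R)$ with boundary element $\gamma$ and convex hull to the right of the imaginary axis. Each $q\in\Phi_k-\langle\gamma\rangle$ has the form
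$$q(z)=\lambda\frac{z-u}{z-v},\qquad\lambda,u,v>0.$$

Put $\epsilon(q)=|1-u/v|^{1/2}$. This depends only on the double coset $\langle\gamma\rangle q\langle\gamma\rangle$, and it tends to zero as the distance between the axis of $\gamma$ and its $q$-translate tends to infinity. So we may assume that always $\epsilon(q)\le\frac12$. Moreover, for each $\epsilon_0>0$, only finitely many double cosets in all the $\Phi_k$ together have $\epsilon(q)\ge\epsilon_0$.

Measure lengths in $\mathbb C^*$ by $|dz|/|z|$, which dominates the spherical metric. For $\operatorname{Re}z\le0$,
$$\Big|\frac{zq'(z)}{q(z)}\Big|=\frac{|z|\,|u-v|}{|z-u|\,|z-v|}\le\epsilon(q)^2\le\frac14 .$$
Also $q(z)/\lambda-1=(v-u)/(z-v)$. So $q$ maps the complement of the disc $\{|z-v|\le\epsilon(q)v\}$ into the disc $\{|z-\lambda|\le\epsilon(q)\lambda\}$. Both discs lie in the open right half-plane.

Take $n_k^5$ copies of $\Phi_k$ for each $k$, and index all the copies by $j$. Choose pairwise disjoint open sectors $V_j$ with vertex 0 in the first quadrant. Let $h_j$ be the orientation-preserving homeomorphism that preserves $|z|$, maps the right half-plane onto $V_j$, and is affine in the argument on each of the right and left half-planes. Conjugate the $j$-th copy by $h_j$, and call the result the *page* $Q_j$.

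The map $h_j$ commutes with $\gamma$. It does not increase lengths on the right half-plane, and $h_j^{-1}$ does not increase lengths outside $V_j$.

Call the groups $\beta^iQ_j\beta^{-i}$, $0\le i\le3$, the *factors*. Their sectors $\beta^iV_j$ are pairwise disjoint. An element $q\notin\langle\gamma\rangle$ of a factor with sector $V$ has the following properties.

(i) There are closed topological discs $D^\pm(q)\subset V$, of path diameter at most $4\epsilon(q)$, such that $q$ maps the complement of $D^-(q)$ into $D^+(q)$.

(ii) The map $q$ multiplies lengths of paths in $\mathbb C^*-V$ by at most $\frac14$.

### The group

Let $G$ be the amalgamated product of $\langle\beta\rangle$ and all the $Q_j$ over $\langle\gamma\rangle$. It is torsion-free and acts on $S^2$ preserving orientation. The factors generate a normal subgroup $G_0$ of index 4.

Each element of $G_0-\langle\gamma\rangle$ is a reduced word $q_1\cdots q_m$, with letters outside $\langle\gamma\rangle$ and consecutive letters in different factors. By (i), it maps $\{0,\infty\}$ into $\mathbb C^*$. So $G_0$ acts faithfully. The kernel of the action of $G$ is then finite, hence trivial.

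**The action is a convergence action.** It suffices to consider a sequence of distinct elements of $G_0-\langle\gamma\rangle$. For a reduced word $g=q_1\cdots q_m$ and any $l$, the map $g$ sends the complement of
$$(q_{l+1}\cdots q_m)^{-1}D^-(q_l)\qquad\text{into}\qquad q_1\cdots q_{l-1}D^+(q_l).$$
By (i) and (ii), these two discs have diameters at most $4\epsilon(q_l)4^{-(m-l)}$ and $4\epsilon(q_l)4^{-(l-1)}$. So there is a collapsing subsequence if the word lengths are unbounded, or if the numbers $\epsilon(q_l)$ are not bounded away from zero.

Otherwise the lengths are bounded and the letters lie in finitely many double cosets. A subsequence then has the form
$$g_n=w_0\,\gamma^{l_1(n)}\,w_1\cdots\gamma^{l_t(n)}\,w_t,\qquad t\ge1,$$
where each $l_i(n)$ tends to $+\infty$ or $-\infty$, the $w_i$ are fixed, and $w_1,\dots,w_{t-1}$ are nonempty reduced words.

The sequence $\gamma^{l_t(n)}w_t$ collapses to $0$ or $\infty$. The word $w_{t-1}$ moves that point into $\mathbb C^*$, away from the repeller of the next power of $\gamma$. Continuing from right to left shows that $g_n$ collapses.

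**Every nontrivial element is loxodromic.** Passing to a fourth power, we need only consider $G_0$. Nontrivial elements conjugate into a factor are loxodromic. Any other nontrivial element is conjugate to a reduced word $q_1\cdots q_m$ whose first and last letters lie in different factors. By (i) and Brouwer's theorem, this word has fixed points in the disjoint discs $D^+(q_1)$ and $D^+(q_m^{-1})$. So it is loxodromic.

### The group is not Kleinian

Suppose that $G$ is embedded as a discrete subgroup of $\operatorname{Isom}\mathbb H^3$.

**The isometry $\gamma$ is not parabolic.** The isometry $\alpha=\beta^2$ preserves orientation. For a page $Q$, the subgroup $\langle\alpha\rangle*_{\alpha^2=\gamma}Q$ is the fundamental group of a closed nonorientable surface $P$, on which $\alpha$ is one-sided. Let $M$ be the quotient of $\mathbb H^3$ by this subgroup, so that $M\simeq P$.

Use coefficients in $\mathbb Z/2$, and let $\xi\in H^1_c(M)$ be Poincaré dual to $[P]$. For $y\in H^1(M)$, Wu's formula $Sq^1(\xi y)=w_1(M)\,\xi y$ gives
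$$\big\langle\,\xi y+y^2+w_1(M)y,\ [P]\,\big\rangle=0 .$$
On $P$ we have $y^2=w_1(P)y$. Hence the image of $\xi$ in $H^1(P)$ is $w_1(P)+w_1(M)$, and $\xi(\alpha)=1$.

Since $\xi$ has compact support, $\alpha$ cannot be represented by loops leaving every compact subset of $M$. So $\alpha$ is not parabolic, and neither is $\gamma$.

**There are too many pages.** Let $A$ be the axis of $\gamma$, let $\ell>0$ be its translation length, and fix $x_0\in A$.

Let $Q$ be a page of genus $n$. Realize it by a pleated surface, spinning an ideal triangulation about the boundary [Th, Chapter 8]. The ideal triangles are nondegenerate, because the stabilizer in $Q$ of an endpoint of $A$ is $\langle\gamma\rangle$. We obtain a hyperbolic surface with geodesic boundary of length $\ell$ and area less than $4\pi n$. Its universal cover has an equivariant 1-Lipschitz map to $\mathbb H^3$ that takes boundary lines to the corresponding translates of $A$.

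An embedded boundary collar of width $w$ has area $\ell\sinh w$. So some $q\in Q-\langle\gamma\rangle$ satisfies
$$d(A,qA)\le2\operatorname{arcsinh}(4\pi n/\ell).$$
Multiplying $q$ on both sides by powers of $\gamma$, we obtain
$$d(x_0,qx_0)\le2\log n+C,$$
where $C$ depends only on $\ell$.

Distinct pages meet in $\langle\gamma\rangle$, so they give distinct elements $q$. The ball of radius $2\log n_k+C$ about $x_0$ therefore contains at least $n_k^5$ points of the orbit $Gx_0$.

On the other hand, this orbit is uniformly separated, and a ball of radius $r$ in $\mathbb H^3$ has volume $O(e^{2r})$. So the ball contains only $O(n_k^4)$ orbit points. Since $n_k\to\infty$, this is a contradiction. ∎
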